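\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Tan}{\operatorname{Tan}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\id}{\mathrm{id}}

\title{Rigidity of dynamical Lagrange and Markov spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Horseshoes, Lagrange spectrum, Markov spectrum, regular Cantor sets, spectral rigidity}

\begin{document}

\begin{abstract}
Let $\Lambda$ be a horseshoe of a real-analytic area-preserving surface diffeomorphism $\varphi$, and let $f$ be a real-analytic function. The Lagrange spectrum of $(\varphi,\Lambda,f)$ is a subset of $\R$, with no record of which orbit produces which value.

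We show that this set determines the dynamics and the function. Under a transversality condition on the functions and a non-lattice condition on the multipliers, two triples with the same Lagrange (or Markov) spectrum have iterates that are analytically conjugate near periodic points, by a map carrying one function to the other. On compact surfaces, under two further conditions of generic type, the diffeomorphisms themselves are globally analytically conjugate, up to time reversal. Any initial piece of the spectrum with positive Hausdorff dimension is enough.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Classical Markov and Lagrange spectra}

For a bi-infinite sequence $(a_n)$ of positive integers, put
$$\lambda_n=[a_n;a_{n+1},\dots]+[0;a_{n-1},a_{n-2},\dots].$$
The finite values of $\limsup_{n\to\infty}\lambda_n$ form the \emph{Lagrange spectrum} $L$, and those of $\sup_n\lambda_n$ form the \emph{Markov spectrum} $M$. By Perron's formulas, these sets describe the quality of rational approximation to real numbers and the minima of indefinite binary quadratic forms (see \cite{CF}). Three landmarks of their theory are the following:
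\begin{itemize}
\item below $3$, both sets consist of a sequence converging to $3$ (Markov);
\item both contain a half-line (Hall);
\item the sets $L\cap(-\infty,t)$ and $M\cap(-\infty,t)$ have equal Hausdorff dimension, which is continuous in $t$ and positive for $t>3$ (Moreira \cite{Mo}).
\end{itemize}
The definitions involve only a hyperbolic dynamical system and a function on its phase space, so they make sense for horseshoes.

\subsection{Dynamical Markov and Lagrange spectra}\label{ss.dyn}

Let $\varphi$ be a diffeomorphism of a surface $S$, let $\Lambda$ be a horseshoe\footnote{An infinite, compact, totally disconnected, transitive and locally maximal hyperbolic set. A \emph{subhorseshoe} is a horseshoe contained in $\Lambda$.} of $\varphi$, and let $f:S\to\R$. We write $m_f(z)=\sup_{n\in\Z}f(\varphi^nz)$ and
$$L_{\varphi,f}=\Big\{\limsup_{n\to+\infty}f(\varphi^nz):z\in\Lambda\Big\},\qquad M_{\varphi,f}=m_f(\Lambda),\qquad \Lambda_t=\{z\in\Lambda:m_f(z)\le t\}.$$
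By compactness, $M_{\varphi,f}$ is closed, $L_{\varphi,f}\subset M_{\varphi,f}$, and $M_{\varphi,f}\cap(-\infty,t]\subset f(\Lambda_t)$.

Moreira and Roma\~na \cite{MoRo} found intervals in these spectra for typical horseshoes of dimension greater than one. Cerqueira, Matheus and Moreira \cite{CMM} proved that, for generic area-preserving $\varphi$ and generic $f$,
$$\dim(L_{\varphi,f}\cap(-\infty,t))=\dim(M_{\varphi,f}\cap(-\infty,t))$$
is continuous in $t$ and is twice the dimension of the unstable projection of $\Lambda_t$, provided that $\dim\Lambda<1$. Lima, Moreira and Villamil \cite{LMV} treated horseshoes of any dimension.

Thus the spectrum remembers the dimensions of the sets $\Lambda_t$. In this paper we ask what else it remembers. The analogous question for periodic orbits has been studied with a \emph{marking}, that is, with each number labelled by its orbit. For instance, De Simoi, Kaloshin and Leguil \cite{DKL} and Osterman \cite{Os} recover analytic data of open billiards from the marked length spectrum. Here there is no marking, and the spectrum is locally a union of nonlinear sums of Cantor sets, which may overlap.

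We use the standard description of $\Lambda$ (see \cite{PT}). Fix a Markov partition into small disjoint rectangles. Each rectangle has $C^{1+\alpha}$ coordinates $(x,y)$ in which $\Lambda$ is a product and its local unstable manifolds are horizontal. The coordinates $x$ and $y$ of the points of $\Lambda$ range over regular Cantor sets $K^u$ and $K^s$. On these sets, $\varphi$ and $\varphi^{-1}$ respectively induce $C^{1+\alpha}$ expanding maps, both denoted by $\sigma$. For a compact invariant set $H\subset\Lambda$, we write $K^u(H)$ and $K^s(H)$ for its projections. The \emph{multiplier} of a saddle periodic orbit is the modulus of its unstable eigenvalue.

\subsection{Statement of the main result}

\begin{definition}
A triple $(\varphi,\Lambda,f)$ is \emph{admissible} if $\varphi$ and $f$ are real-analytic, $\varphi$ preserves a real-analytic area form, and:
\begin{itemize}
\item[(H1)] at each point of $\Lambda$, $df$ vanishes neither on $E^s$ nor on $E^u$;
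\item[(H2)] there is no subhorseshoe whose multipliers are all integer powers of one number.
\end{itemize}
\end{definition}

Let $(\varphi,\Lambda,f)$ and $(\psi,\Gamma,g)$ be admissible triples on surfaces $S$ and $S'$. We call them \emph{isospectral} if, for some $T\in\R$, the set $L_{\varphi,f}\cap(-\infty,T)$ has positive Hausdorff dimension and
$$L_{\varphi,f}\cap(-\infty,T)=L_{\psi,g}\cap(-\infty,T),$$
or if the same holds for the Markov spectra. In particular, triples with equal Lagrange spectra, or with equal Markov spectra, are isospectral.\footnote{Both spectra have positive dimension, by Lemma \ref{l.top}(c): a set of dimension greater than $\delta(H)$ in $H$ has an image of positive dimension, because $(x,g)$ are local coordinates.}

\begin{theorem}\label{t.A}
Let $(\varphi,\Lambda,f)$ and $(\psi,\Gamma,g)$ be isospectral admissible triples. Then there are periodic points $p\in\Lambda$ and $q\in\Gamma$, integers $n\ge1$ and $m\ne0$ with $\psi^nq=q$, and a germ of real-analytic diffeomorphism $\Theta:(S',q)\to(S,p)$ such that
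\begin{equation}\label{e.main}
\Theta\circ\psi^n=\varphi^m\circ\Theta\qquad\text{and}\qquad f\circ\Theta=g.
\end{equation}
\end{theorem}

To make the conclusion global, consider the following conditions:
\begin{itemize}
\item[(G1)] for each $m\ge1$, the functions $f\circ\varphi^{mk}$, $k\in\Z$, separate the points of $S$, and their differentials span every cotangent space;
\item[(G2)] distinct saddle periodic orbits of $\varphi$ have multiplicatively independent multipliers.
\end{itemize}

\begin{theorem}\label{t.B}
In the setting of Theorem \ref{t.A}, let $S$ and $S'$ be compact and connected.
\begin{itemize}
\item[(i)] If $(\varphi,f)$ satisfies \textup{(G1)}, then $\Theta$ extends to a real-analytic map $S'\to S$ satisfying \eqref{e.main}.
\item[(ii)] If both pairs satisfy \textup{(G1)} and \textup{(G2)}, then this extension is a diffeomorphism, and
$$\Theta\circ\psi\circ\Theta^{-1}=\varphi^{\pm1},\qquad f\circ\Theta=g.$$
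\end{itemize}
\end{theorem}

\begin{remark}
Condition (H1) defines the class of functions used in \cite{CMM}, which is open and dense when $\dim\Lambda<1$. No bound on $\dim\Lambda$ is used below. Condition (G2) implies (H2); restricted to $\Lambda$, it is one of the two conditions defining the residual set of diffeomorphisms in \cite{CMM}. Condition (G1) is the conclusion of Takens' embedding theorem for each $\varphi^m$ (see \cite{Ta,SYC}). We do not know whether (H2) can be dropped from Theorem \ref{t.A}.
\end{remark}

\begin{remark}
Lifting a triple to a finite cover does not change its spectra, so the map in (i) need not be injective. Time reversal does not change the Markov spectrum. In the smooth category $f$ can be modified freely off $\Lambda$, so \eqref{e.main} cannot hold there. However, analyticity is used only from Subsection \ref{ss.conj} on, and Propositions \ref{p.equiv} and \ref{p.marking} are valid for $C^2$ data.
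\end{remark}

\section{Proof of the main result}

The proof takes place just above the level where the spectra acquire positive dimension. The Cantor sets involved there are so thin that a linear relation with typical slope between their blow-ups must split into one relation for each variable. This shows that the largest Cantor sets of the two systems are locally diffeomorphic. Such diffeomorphisms are described by a finite automaton, which supplies the missing marking. By varying the level, we see that the automaton preserves many Markov values. Finally, Moser's normal form turns it into an analytic conjugacy.

The use of small dimension against embeddings of Cantor sets is in the spirit of Feng--Xiong \cite{FX} and Algom \cite{Al}. Equidistribution of slopes under magnification is central in Hochman--Shmerkin \cite{HS}. Other borrowed ideas are credited where they appear.

Throughout, the two triples are admissible and isospectral. We only use the resulting inclusions
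\begin{equation}\label{e.incl}
L_{\psi,g}\cap(-\infty,T)\subset M_{\varphi,f},\qquad L_{\varphi,f}\cap(-\infty,T)\subset M_{\psi,g},
\end{equation}
and the fact that $M_{\varphi,f}\cap(-\infty,T)$ has positive dimension. Statements made for one triple apply to the other as well. We take the Markov rectangles so small that the partial derivatives of $f$ and $g$ in the coordinates $(x,y)$ do not vanish on them.

\subsection{Some preliminaries}

Let $H$ be a subhorseshoe. Since area is preserved, $K^u(H)$ and $K^s(H)$ have the same dimension $\delta(H)$. Let $K$ be one of them. After taking words of a fixed length as new letters, $K=\bigsqcup_aK_a$ is a regular Cantor set for $\sigma$. It is Ahlfors $\delta(H)$-regular, and a proper compact invariant subset of $H$ has projections of smaller dimension.

For a word $w$ ending in $a$, let $K(w)$ be its cylinder, $I(w)$ the convex hull of $K(w)$, and $b_w:I_a\to I(w)$ the inverse branch. Words are concatenated by identifying a last letter with a first letter. A \emph{loop} begins and ends with the same letter. By bounded distortion, the $b_w$ extend to a fixed neighborhood of $I_a$, the functions $\log|b_w'|$ have uniformly bounded $\alpha$-H\"older seminorms, and there is $c>0$ such that
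\begin{equation}\label{e.gaps}
|I(w')|\ge c|I(w)|,\qquad \operatorname{dist}(K(w),K\setminus K(w))\ge c|I(w)|
\end{equation}
whenever $w'$ extends $w$ by one letter.

A \emph{local equivalence} from $K$ to $K'$ is a $C^{1+\alpha}$ diffeomorphism $h:J\to J'$ of open intervals with $h(K\cap J)=K'\cap J'\neq\emptyset$. Let $\Tan K$ be the set of local Hausdorff limits of $\rho_j(K-x_j)$, where $x_j\in K$ and $|\rho_j|\to\infty$. Bounded distortion gives the following standard facts (cf. \cite{Su,BF}):
\begin{itemize}
\item $\Tan K$ is compact, and is stable under $X\mapsto\rho(X-x)$ for $x\in X$ and $\rho\ne0$;
\item its members are Ahlfors $\delta(H)$-regular with uniform constants;
\item for each $X\in\Tan K$, there is a local equivalence from $K$ to $X$ whose range contains $0$.
\end{itemize}

We also use the standard fact that porous subsets of Ahlfors regular sets have smaller dimension (see \cite{DS}), in the following form.

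\begin{lemma}\label{l.porous}
Let $X\subset\R^k$ be Ahlfors $a$-regular at small scales, and let $R>1$. There is $\varepsilon>0$, depending only on $R$, $a$ and the regularity constant, with the following property. If $Y\subset X$ is bounded and $\overline{\dim}_BY>a-\varepsilon$, then there are arbitrarily small $r>0$ and points $p\in Y$ such that each point of $X\cap B(p,Rr)$ is within $r/R$ of $Y$.
\end{lemma}

The next lemma is a variant of Furstenberg's microset principle \cite{Fu}. Given a bounded set $Z\subset\R^4$ and $\beta>0$, call a dyadic cube of side $2^{-n}$ \emph{thick} if, for every $k\ge1$, at least $2^{\beta k}$ of its subcubes of side $2^{-n-k}$ meet $Z$.

\begin{lemma}\label{l.thick}
If $\dim Z>\beta$, then some point of $Z$ lies in a thick cube of side $2^{-n}$ for a set of $n$ of positive upper density.
\end{lemma}

\begin{proof}
Give unit mass to each unit cube meeting $Z$, and pass the mass down as follows. A thick cube divides its mass equally among its children that meet $Z$. Any other cube divides it equally among its descendants that meet $Z$ at a depth $k$ where there are fewer than $2^{\beta k}$ of them. If the lemma fails, every point of $Z$ lies, for infinitely many $n$, in a cube of side $2^{-n}$ that receives mass at least $2^{-\beta n}16^{-o(n)}$. Hence $\dim Z\le\beta$.
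\end{proof}

For $x$ in $K^u$ or $K^s$ and $\tau\ge0$, let $k(\tau)$ be the largest $k$ with $\log|(\sigma^k)'(x)|\le\tau$, and put
$$A_\tau(x)=\tau-\log|(\sigma^{k(\tau)})'(x)|.$$
We call $(x,y)$ \emph{equidistributed} if, for some $u\in\R$, the function $\tau\mapsto A_{\tau+u}(y)-A_\tau(x)$ has an absolutely continuous asymptotic distribution as $\tau\to\infty$. This property is unchanged when $\sigma$ is applied to $x$ or to $y$.

A point of $K$ is \emph{one-sided} if $K$ does not accumulate on it from both sides. This property is $\sigma$-invariant, and one-sided points are eventually mapped to endpoints of the intervals $I_a$. So all but finitely many periodic orbits of $H$ have no one-sided coordinate in $K^u(H)$ or $K^s(H)$. We call these orbits \emph{two-sided}.

\begin{lemma}\label{l.top}
Let $H\subset\Gamma$ be a subhorseshoe, $t^*=\max_Hg$ and $\varepsilon>0$.
\begin{itemize}
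\item[(a)] The value $t^*$ is attained at finitely many points of $H$. None of them lies on, or is homoclinic to, a two-sided periodic orbit.
\item[(b)] There is a subhorseshoe $H_0\subset H$ with $\max_{H_0}g<t^*$ and $\delta(H_0)>\delta(H)-\varepsilon$.
\item[(c)] There is a set $W\subset H$ of equidistributed points with $\dim W>2\delta(H)-2\varepsilon$ and $g(W)\subset L_{\psi,g}$.
\end{itemize}
\end{lemma}

\begin{proof}
In each rectangle of a fine Markov partition for $H$, the set $H$ is a product and $g$ is strictly monotone in both variables. So the maximum is attained only at a corner, whose coordinates are one-sided. This proves (a). Item (b) follows from the standard fact that deleting small enough neighborhoods of finitely many points lowers the dimension of a horseshoe arbitrarily little.

For (c), we adapt a construction from \cite{MoRo,CMM}. Consider the suspensions of $\sigma$ on $K^u(H_0)$ and $K^s(H_0)$, with roof $\log|\sigma'|$ and with the Gibbs measures equivalent to Hausdorff measure. Such a suspension is weakly mixing unless its periods lie in a discrete subgroup of $\R$ \cite[Chapter 6]{PP}, and this is excluded by (H2). So the product of the two suspensions is ergodic. Since $A_\tau$ is the height coordinate, Birkhoff's theorem shows that almost every pair in $K^u(H_0)\times K^s(H_0)$ is equidistributed.

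Consider the equidistributed points $z\in H$ whose itineraries eventually follow $H_0$ in both directions and which satisfy $m_g(z)>\max_{H_0}g$. Looking near a maximum point of $g|_H$, we see that they form a set of dimension $2\delta(H_0)$. For each of them, $m_g(z)$ is attained on the orbit. So the subset $W$ where $m_g(z)=g(z)$ has the same dimension. Given $z\in W$, concatenate longer and longer central blocks of its itinerary, joined by words of $H_0$. The limsup of $g$ along the resulting orbit is $g(z)$.
\end{proof}

\subsection{The bottom of the spectra}

Let $\ent(t)$ be the larger of the topological entropies of $\Lambda_t$ and $\Gamma_t$, and put $t_0=\inf\{t:\ent(t)>0\}$. The box dimensions of $\Lambda_t$ and $\Gamma_t$ are $O(\ent(t))$, so $t_0<T$. The next lemma is a short form of the argument with good positions in \cite{Mo,CMM}.

\begin{lemma}\label{l.bottom}
We have $\ent(t_0)=0$, and $\ent(t)\to0$ as $t\downarrow t_0$.
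\end{lemma}

\begin{proof}
Entropy is continuous along decreasing intersections of subshifts. So it suffices to show that if $\Lambda_t$ has positive entropy, then so does $\Lambda_{t'}$ for some $t'<t$.

Let $\mu$ be an ergodic measure of positive entropy on $\Lambda_t$. Its conditional measures on local stable and unstable sets have no atoms. Hence there are $r>0$ and a set $Z$ with $\mu(Z)>0$ such that each $z\in Z$ has points of $\Lambda_t$ on both sides, at distance at least $r$, in both of its local invariant manifolds. By monotonicity of $f$ and bounded distortion, there is $c_1>0$ such that, for $z\in Z$ and $n\ge0$,
$$t-f(\varphi^nz)\ge c_1\|D\varphi^n|E^s_z\|,\qquad t-f(\varphi^{-n}z)\ge c_1\|D\varphi^{-n}|E^u_z\|.$$

Take a two-sided cylinder $U$ of small diameter $\rho$ with $\mu(U\cap Z)>0$. Since $\mu$ has no atoms, there are two orbit segments that start and end in $U\cap Z$ and have non-commuting itineraries. Their concatenations form a set of positive entropy. At time $n$ of a segment from $z$ to $z'=\varphi^Nz$, a concatenated orbit is at distance
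$$O(\rho)\big(\|D\varphi^n|E^s_z\|+\|D\varphi^{n-N}|E^u_{z'}\|\big)$$
from $\varphi^nz$. For small $\rho$, this uses up at most half of the margin $t-f(\varphi^nz)>0$. Only two segments occur, so all these orbits lie in one $\Lambda_{t'}$ with $t'<t$.
\end{proof}

For $t_1>t_0$, let $E$ be one of the four projections of $\Lambda_{t_1}$ and $\Gamma_{t_1}$. Let $P$ be the bounded set of all limit points, for the four choices of $E$, of the numbers
$$\frac{b_w(x')-b_w(x)}{b_w'(x)},\qquad b_w(x),\,b_w(x')\in E,\quad |w|\to\infty,$$
where $w$ is a word of the original Markov partition. Such a number is determined up to $O(\theta^k)$ by the last $k$ letters of $w$ and the first $k$ letters of $x$ and $x'$, with $\theta<1$ independent of $t_1$. Thus $\overline{\dim}_BP=O(\ent(t_1))$.

We fix $t_1\in(t_0,T)$ so close to $t_0$ that $\overline{\dim}_BP<1/12$ and both Markov spectra have dimension less than $1$ below $t_1$. Let $\cE$ be the set of numbers $\pm D_1/D_2$, where $D_1$ and $D_2\neq0$ are determinants of size at most $3$, with entries in $P$, that differ in only one column. At most $12$ entries are involved, so
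\begin{equation}\label{e.null}
\cE\text{ has zero Lebesgue measure.}
\end{equation}
By \eqref{e.gaps}, the set $P$ captures blow-ups in two ways, for a suitable $c_2>0$:
\begin{itemize}
\item[(P1)] if $x,x_j\in E$, $\tau_j\to\infty$, $|x_j-x|\le c_2e^{-\tau_j}$ and $A_{\tau_j}(x)\to A$, then the limit points of $e^{\tau_j}(x_j-x)$ lie in $\pm e^AP$, the sign being that of $(\sigma^{k(\tau_j)})'(x)$;
\item[(P2)] if $K\subset E$, every bounded part of a set in $\Tan K$ lies in a multiple of $P$.
\end{itemize}

Let $\cT=(t_0,t_1)\setminus(M_{\varphi,f}\cup M_{\psi,g})$. This set is open and dense in $(t_0,t_1)$. For $t\in\cT$, the sets $\Lambda_t$ and $\Gamma_t$ do not change when $t$ is slightly increased, so they are subshifts of finite type. Their irreducible \emph{components} are subhorseshoes or periodic orbits. An orbit whose two limit sets lie in the same component belongs to that component. Let $\delta(t)>0$ be the largest value of $\delta(H)$ among the components of both sets. Components attaining it are called \emph{top components}.

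\subsection{Recovering the Cantor sets}

\begin{proposition}\label{p.equiv}
Let $t\in\cT$ and let $H$ be a top component of $\Gamma_t$. Then $\Lambda_t$ has a top component $H'$ with a local equivalence from $K^u(H)$ to $K^u(H')$ or to $K^s(H')$.
\end{proposition}

By symmetry, it follows that both $\Lambda_t$ and $\Gamma_t$ have top components.

\begin{proof}
Write $\delta=\delta(t)$, and let $\beta<2\delta$ be close to $2\delta$.

\emph{Step 1: blowing up the coincidence of values.} Take $W$ as in Lemma \ref{l.top}, with $\dim W>\beta$. By \eqref{e.incl}, for each $z\in W$ there is $w\in\Lambda_t$ with $g(z)=f(w)$. The forward itinerary of $w$ eventually follows a component $H_+$, and its backward itinerary eventually follows a component $H_-$. There are countably many choices of rectangles, components and transient words. Fixing one, we get a set $Z\subset\R^4$ of such pairs $(z,w)$ with $\dim Z>\beta$, in which the coordinates of $w$ range over fixed branch images of pieces of $K^u(H_+)$ and $K^s(H_-)$.

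Take the point $(z,w)\in Z$ given by Lemma \ref{l.thick}. Write $z=(x,y)$, and let $u$ be the shift in the definition of equidistribution. Consider the times $\tau$ at which $(z,w)$ lies in a thick cube whose side is between $c_3e^{-\tau-1}$ and $c_3e^{-\tau}$, where $c_3$ is small enough for (P1) to apply. These times have positive upper density. So the limit points of $A_{\tau+u}(y)-A_\tau(x)$ along them form a compact set of positive Lebesgue measure.

Along a sequence of such times, magnify the part of $Z$ in the thick cube by $e^\tau$ around $(z,w)$, and pass to a limit $Z_\infty$. Then $\underline{\dim}_BZ_\infty\ge\beta$. The four coordinates $\xi_1,\dots,\xi_4$ take their values on $Z_\infty$ in tangent sets of $K^u(H)$, $K^s(H)$, $K^u(H_+)$ and $K^s(H_-)$, respectively. They satisfy
\begin{equation}\label{e.linear}
g_x\xi_1+g_y\xi_2=f_x\xi_3+f_y\xi_4,
\end{equation}
where the partial derivatives are evaluated at $z$ and $w$ and are nonzero. By (P1), we have $\xi_i=\kappa_ip_i$ with constants $\kappa_i\ne0$ and functions $p_i:Z_\infty\to P$. The number $s=g_y\kappa_2/(g_x\kappa_1)$ has modulus
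$$|g_y/g_x|\,\exp\big(\lim(A_{\tau+u}(y)-A_\tau(x))-u\big).$$
By \eqref{e.null}, we can choose the sequence so that $s\notin\cE$.

\emph{Step 2: the relation splits.} Let $V$ be the span of the functions $p_3$ and $p_4$. By \eqref{e.linear}, $p_1+sp_2\in V$. Suppose that $p_2\notin V$. Take a basis of $V$ among $p_3,p_4$, and evaluate it, together with $p_2$, at $\dim V+1$ points that give a nonzero determinant. Cramer's rule then yields $s\in\cE$, which is false.

So $\xi_1$ and $\xi_2$ are linear forms in $(\xi_3,\xi_4)$ on $Z_\infty$. Therefore the projection $Y$ of $Z_\infty$ to the $(\xi_3,\xi_4)$-plane has $\underline{\dim}_BY\ge\beta$. For $\beta$ close to $2\delta$, this forces $H_+$ and $H_-$ to be top components. It also shows that $Y$ is not contained in a line, so \eqref{e.linear} is an identity of linear forms. There are two possibilities:
\begin{itemize}
\item[I)] one of the forms $\xi_1,\xi_2$ involves both $\xi_3$ and $\xi_4$;
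\item[II)] $\xi_1$ is a nonzero multiple of $\xi_3$ or of $\xi_4$.
\end{itemize}
We let $\beta\to2\delta$ along a sequence for which $H_\pm$, the case, and the indices involved are fixed.

\emph{Step 3: case I is impossible.} After rescaling $\xi_3$ and $\xi_4$, the form in question is $\xi_3+\xi_4$. Apply Lemma \ref{l.porous} to $Y$ inside the product of tangent sets containing it. Recenter, rescale and pass to the limit. We obtain
$$X_++X_-\subset X,$$
with $X_+\in\Tan K^u(H_+)$, $X_-\in\Tan K^s(H_-)$, and $X$ a tangent set of $K^u(H)$ or $K^s(H)$.

Let $\mathcal D$ be the set of ratios $|b/a|$, over all such triples and all nonzero $a\in X_+$ and $b\in X_-$. By compactness, $\mathcal D$ is closed in $(0,\infty)$. Since $a,b\in X$, (P2) gives $\mathcal D\subset\cE$. By recentering, $\mathcal D$ contains every ratio of a nonzero distance in $X_-$ to a nonzero distance in $X_+$.

Let $\lambda$ and $\mu$ be multipliers of periodic orbits in $H_+$ and $H_-$. As $X_+$ contains a $C^1$ copy of a piece of $K^u(H_+)$, it contains pairs of points at distances $(C+o(1))\lambda^{-n}$, $n\to\infty$, for some $C>0$. The same holds for $X_-$ and $\mu$. Hence $\log\mathcal D$ contains a coset of the closure of $\Z\log\lambda+\Z\log\mu$. By (H2), we can choose $\lambda$ to make this group as dense in $\R$ as we wish. So $\mathcal D=(0,\infty)$, contradicting \eqref{e.null}.

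\emph{Step 4: case II.} After rescaling, we have $X\in\Tan K^u(H)$ and a tangent set $X'$ of $K^u(H_+)$ or $K^s(H_-)$ such that a bounded part of $X\cap X'$ has upper box dimension at least $\beta-\delta$. Apply Lemma \ref{l.porous} to this part inside the Ahlfors $\delta$-regular set $X\cup X'$, and let $\beta\to2\delta$. In the limit, the two Cantor sets have a common tangent set. Each is locally equivalent to it near $0$, which proves the proposition.
\end{proof}

\subsection{A component that stays on top}

We want to apply Proposition \ref{p.equiv} to one component at all levels in an interval. The following lemma lets us insert prescribed futures without crossing the level.

\begin{lemma}\label{l.insert}
Let $H\subset\Gamma$ be a subhorseshoe and $t^*=\max_Hg$. Let $O\subset H$ be a two-sided periodic orbit with loop $u_0$, and let $F\subset H$ be a compact invariant set made of $O$ and of orbits homoclinic to $O$. There are $k_0$ and $t'<t^*$ such that, for every word $v$ ending in $u_0^{2k_0}$, there is $N$ with the following property.

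Let $t>t'$, and let $\underline y$ be a past that can be followed by $v$. Suppose that every continuation of $\underline y$ of length $N$ in $H$ is realized by a point of $H\cap\Gamma_t$. Then $\underline y\,v\,\underline x\in\Gamma_t$ for every future $\underline x$ with $u_0^\infty\underline x\in F$.
\end{lemma}

\begin{proof}
By Lemma \ref{l.top}(a), we can choose $t'$ with $\max_Fg<t'<t^*$. Place time $0$ in the middle of the final block $u_0^{2k_0}$. For large $k_0$, the orbit of $z=\underline y\,v\,\underline x$ is so close to $F$ at positive times that $g<t'$ there.

Since $O$ is two-sided, for large $k_0$ there are two words with the same first letter as $u_0$ whose cylinders lie on opposite sides of $K(u_0^{k_0})$. For large $N$, the hypothesis provides points $z^\pm\in\Gamma_t$ that have the itinerary of $z$ up to time $0$ and then follow these two words. At each time $n\le0$, the point $\psi^nz$ lies between $\psi^nz^-$ and $\psi^nz^+$ on a local unstable manifold. By monotonicity, $g(\psi^nz)\le t$.
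\end{proof}

\begin{lemma}\label{l.stay}
There are $t_2\in\cT$ and a top component $H$ of $\Gamma_{t_2}$ such that, with $t^*=\max_Hg>t_0$:
\begin{itemize}
\item $\delta(t)\to\delta(H)$ as $t\uparrow t^*$ in $\cT$;
\item each two-sided periodic orbit of $H$ lies in a top component of $\Gamma_t$ for all $t\in\cT$ slightly less than $t^*$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $t_2\in\cT$ minimizing the number of top components of $\Gamma_{t_2}$, and call them $H_1,\dots,H_k$. Let $H$ be one for which $t^*=\max_Hg$ is least. We have $t^*>t_0$ by Lemma \ref{l.bottom}, and the first item follows from Lemma \ref{l.top}(b).

Let $t\in\cT$ be slightly less than $t^*$. Each top component $H''$ of $\Gamma_t$ has $\delta(H'')$ close to $\delta(H)$, so it lies in some $H_i$. Moreover $\max_{H_i}g=t^*$, because otherwise the projections of $H_i\cap\Gamma_{t^*}$ would have smaller dimension.

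Fix in advance a two-sided periodic orbit $O_i$ in each $H_i$. For any prescribed $N$, if $t$ is close enough to $t^*$, Lemma \ref{l.porous} gives arbitrarily long words all of whose continuations of length $N$ in $H_i$ occur in $H''$. Since $H''$ is of finite type, Lemma \ref{l.insert} with $F=O_i$ gives an orbit in $\Gamma_t$ from $H''$ to $O_i$. The same argument for $\psi^{-1}$ gives an orbit from $O_i$ to $H''$. So $O_i\subset H''$.

Thus each $H_i$ contains at most one top component of $\Gamma_t$. By minimality of $k$, each contains exactly one, and that component contains $O_i$.
\end{proof}

From now on $t_2$, $H$ and $t^*$ are fixed, and $K=K^u(H)$. The letter $K'$ denotes any of the finitely many sets $K^u(H')$, $K^s(H')$, where $H'$ is a top component of $\Lambda_{t_2}$. When $K'$ is a stable Cantor set, we read itineraries in $\Lambda$ with respect to $\varphi^{-1}$. This does not affect $m_f$.

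\subsection{Construction of a finite automaton}

The next two lemmas are versions of the known rigidity of diffeomorphisms between regular Cantor sets (cf. \cite{CP,BF,FN}).

\begin{lemma}\label{l.pin}
Let $0<\varepsilon<c^2/2$, with $c$ as in \eqref{e.gaps}. Let $\xi:I_a\to\R$ be $C^1$, with $|\xi-\id|\le2\varepsilon|I_a|$ and $|\xi'-1|\le\varepsilon$. Let $Y\subset K_a$ satisfy $\xi(Y)\subset K$, and let $x\in K_a$. Suppose that, for each cylinder $K(v)\ni x$, the set $Y\cap K(v)$ comes within $\varepsilon|I(v)|$ of both endpoints of $I(v)$. Then $\xi(x)=x$.
\end{lemma}

\begin{proof}
We show by induction that $|\xi-\id|\le2\varepsilon|I(v)|$ on $I(v)$ for these cylinders. If this holds for the parent of $v$, then \eqref{e.gaps} gives $\xi(Y\cap K(v))\subset K(v)$. So $\xi-\id\ge-\varepsilon|I(v)|$ at a point near the left endpoint, and $\xi-\id\le\varepsilon|I(v)|$ at a point near the right endpoint. The oscillation of $\xi-\id$ on $I(v)$ is at most $\varepsilon|I(v)|$, which completes the induction.
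\end{proof}

Let $h:J\to J'$ be a local equivalence from $K$ to some $K'$. Let $w$ be a long word, ending in $a$, with $I(w)$ in a given compact subinterval of $J$. Let $w'$ be the longest word with $h(K(w))\subset K'(w')$. The \emph{state} of $h$ at $w$ is the restriction to $K_a$ of
$$b_{w'}^{-1}\circ h\circ b_w .$$
Let $\cS$ be the set of states that occur, for some $h$ and some such subinterval, at arbitrarily long words.

\begin{lemma}\label{l.finite}
The set $\cS$ is finite. For each $h$ and each compact subinterval, the states at all sufficiently long words belong to $\cS$.
\end{lemma}

\begin{proof}
For long $w$, the distortion of $h$ on $I(w)$ is negligible. By maximality of $w'$, the image of a state meets two different children of a letter, so its diameter is bounded below. Hence the states at long words extend to maps on $I_a$ that are uniformly bounded in $C^{1+\alpha}$ and have derivatives bounded away from $0$.

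By \eqref{e.gaps}, the image of such a state is the trace of an interval on $K'$, and its distance to the rest of $K'$ is bounded below. So there are finitely many possible images. If two states have the same image and $C^1$-close extensions, Lemma \ref{l.pin} with $Y=K_a$ shows that they are equal. The Arzel\`a--Ascoli theorem now gives both assertions.
\end{proof}

The state at $w$ and one more letter determine the next state and the letters added to $w'$. So $\cS$ is a finite automaton which reads words of $H$ and writes words of $\Lambda$.

Fix a letter $a$. The loops at $a$ act on the states defined on $K_a$ and generate a finite semigroup $\mathcal M$. Let $\mathbf e$ be an idempotent in its minimal ideal, so that $\mathbf e\mathcal M\mathbf e$ is a group. Call a loop \emph{neutral} if it acts as $\mathbf e$. If $u_0$ is neutral and $u$ is any loop at $a$, then some power of $u_0uu_0$ is neutral. Hence every word of $H$ occurs in a neutral loop.

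We fix a neutral loop $u_0$ whose periodic orbit $O$ is two-sided, and we take it to be the square of a neutral loop. Let $\cS_0$ be the set of states fixed by $\mathbf e$. When $\eta\in\cS_0$ reads a neutral loop $u$, it writes a loop $u^\eta$, and
\begin{equation}\label{e.intertwine}
\eta\circ b_u=b_{u^\eta}\circ\eta\quad\text{on }K_a.
\end{equation}
Let $z_u\in H$ and $z_u^\eta\in\Lambda$ be the points with itineraries
$$u_0^\infty\,;\,u\,u_0^\infty\qquad\text{and}\qquad(u_0^\eta)^\infty\,;\,u^\eta\,(u_0^\eta)^\infty,$$
where the semicolon marks time $0$. Put $q=z_{u_0}$ and $p_\eta=z^\eta_{u_0}$.

Differentiating \eqref{e.intertwine} at the fixed point of $b_{u_0}$ shows that $b_{u_0}$ and $b_{u_0^\eta}$ have the same multiplier. In $C^1$ coordinates linearizing these two contractions, $\eta$ commutes with a linear contraction and is differentiable at $0$. Therefore
\begin{equation}\label{e.etalinear}
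\eta\text{ is linear in the linearizing coordinates.}
\end{equation}
Finally, we fix a neutral loop $u_1$ with $z_{u_1}\notin O$.

\subsection{Recovering the marking}

\begin{proposition}\label{p.marking}
There is $t_-\in(t_0,t^*)$ such that, for each $t\in\cT\cap(t_-,t^*)$, some $\eta\in\cS_0$ satisfies
$$m_g(z_u)<t\iff m_f(z_u^\eta)<t\qquad\text{for all neutral loops }u.$$
\end{proposition}

\begin{proof}
It suffices to show that any sequence $s_j\uparrow t^*$ in $\cT$ has a subsequence along which the conclusion holds with $t=s_j$. We pass to subsequences without comment.

Let $H_j$ be the component of $\Gamma_{s_j}$ containing $O$. It is a top component by Lemma \ref{l.stay}. Put $K_j=K^u(H_j)\subset K$. Proposition \ref{p.equiv} gives a local equivalence $h_j$ from $K_j$ to a Cantor set $K_j'$ of a top component $H'_j$ of $\Lambda_{s_j}$. Since $\delta(s_j)\to\delta(H)$, we may assume that all $K_j'$ lie in one of our sets $K'$.

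\emph{Step 1: a limit equivalence.} Apply Lemma \ref{l.porous} to a piece of $K_j$ inside $K\cup h_j^{-1}(K')$, which is Ahlfors regular at small scales with uniform constants. We get balls $B(x_j,R_jr_j)$, with $x_j\in K_j$ and $R_j\to\infty$, in which $K_j$ is $r_j/R_j$-dense in this union. The radii $r_j$ can be as small as we like.

Take a word $w_j$ with $x_j\in K(w_j)$ and $|I(w_j)|\asymp r_j$. Take a word $w_j'$ with $h_j(x_j)\in K'(w_j')$ and with $|I(w'_j)|$ comparable to a large fixed multiple of $|h_j(I(w_j))|$. We may assume that all $w_j$ end with the same letter $a_1$, that all $w'_j$ end with the same letter, and that $w_j$ is longer than the memory of $H_j$. By bounded distortion, the maps
$$\widehat h_j=b_{w_j'}^{-1}\circ h_j\circ b_{w_j}$$
converge in $C^1$, near $I_{a_1}$, to a $C^{1+\alpha}$ diffeomorphism $h$. By the density above, the sets $Y_j=b_{w_j}^{-1}(K_j\cap K(w_j))$ converge to $K_{a_1}$, and $h$ is a local equivalence from $K$ to $K'$.

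\emph{Step 2: exact agreement at a sequence of points.} Fix $\varepsilon$ as in Lemma \ref{l.pin}. Take $N_0$ such that each cylinder has descendants $N_0$ levels below it of relative length less than $\varepsilon$ at both of its ends. Let $\omega_k\in K_a$ be the point with itinerary $u_0^ku_1u_0^\infty$. These points are distinct and converge to the fixed point $\omega$ of $b_{u_0}$.

Consider the itineraries consisting of $u_0^\infty$, then an initial segment of some $u_0^ku_1u_0^\infty$, then any $N_0$ letters, then a word of bounded length leading to $a$, and then $u_0^\infty$. Let $F$ be the closure of the union of their orbits. Each of them departs from $O$ at most twice, for a bounded time. So $F$ consists of $O$ and of orbits homoclinic to $O$. The set $Y\subset K_a$ of futures $\underline x$ with $u_0^\infty\underline x\in F$ satisfies the density hypothesis of Lemma \ref{l.pin} at every $\omega_k$.

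Take $k_0$ from Lemma \ref{l.insert}, and a long word $v$ that starts with $a_1$ and ends with $u_0^{2k_0}$. By Lemma \ref{l.finite}, the state $\eta$ of $h$ at $v$ lies in $\cS_0$. Let $v'$ be the corresponding output word. We extend $\eta$ by the formula $b_{v'}^{-1}\circ h\circ b_v$, and we put
$$\eta_j=b_{v'}^{-1}\circ\widehat h_j\circ b_v,$$
so that $\eta_j\to\eta$ in $C^1$.

Since $Y_j\to K_{a_1}$, Lemma \ref{l.insert} applies, for large $j$, to a past in $H_j$ ending with $w_j$. The orbits it provides go from $H_j$ to $O\subset H_j$, so they lie in $H_j$. Thus $b_v(Y)\subset Y_j$, and hence $\eta_j(Y)\subset K'$. The set $\eta(K_a)$ is open and closed in $K'$, so $\eta^{-1}\eta_j(Y)\subset K$ for large $j$. By Lemma \ref{l.pin}, $\eta_j(\omega_k)=\eta(\omega_k)$ for all $k$. Consequently,
$$\eta_j(\omega)=\eta(\omega)\qquad\text{and}\qquad\eta_j'(\omega)=\eta'(\omega).$$

\emph{Step 3: conclusion.} The map $\eta_j$ sends the germ of $K_j$ at $\omega$ onto the germ of $K_j'$ at $\eta(\omega)$. In particular $p_\eta\in H_j'$. In linearizing coordinates, both germs are invariant under multiplication by the common multiplier, so they equal their own blow-ups. Hence the derivative of $\eta_j$ at $\omega$ maps one onto the other. By \eqref{e.etalinear} and Step 2, so does $\eta$.

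Now $z_u\in H_j$ if and only if the future $u_0^kuu_0^\infty$ belongs to $K_j$ for large $k$, and similarly for $z^\eta_u$. So $z_u\in H_j$ if and only if $z_u^\eta\in H_j'$. As these points are homoclinic to orbits of $H_j$ and $H_j'$, this is the stated equivalence.
\end{proof}

\subsection{Construction of the analytic conjugacy}\label{ss.conj}

By Lemma \ref{l.top}(a), we have $m_g(z_u)<t^*$ for every neutral loop $u$. These values come arbitrarily close to $t^*$, because every word occurs in a neutral loop. So we can fix a neutral loop $u_2$ such that
\begin{equation}\label{e.v}
v:=m_g(z_{u_2})>\max\{t_-,m_g(z_{u_1})\},\qquad v\ne m_f(z_{u_1}^\eta)\quad\text{for all }\eta\in\cS_0.
\end{equation}
We may pad $u_1$ and $u_2$ on both sides with many copies of $u_0$, since this does not change the orbits of $z_{u_1}$ and $z_{u_2}$. Put
$$u(k,l)=u_1u_0^ku_2u_0^lu_1 .$$
Let $z_{kl}$ be the point of the orbit of $z_{u(k,l)}$ at the beginning of $u_2$. Define $z_{kl}^\eta$ in the same way on the orbit of $z^\eta_{u(k,l)}$. Then $z_{kl}\to z_{u_2}$ as $k,l\to\infty$.

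\begin{remark}\label{r.dense}
An analytic germ at $z_{u_2}$ that vanishes at $z_{kl}$ for all large $k,l$ is zero. Indeed, for fixed $k$ these points accumulate inside one local unstable curve, so the germ vanishes on that curve. These curves are distinct and converge to the local unstable curve of $z_{u_2}$.
\end{remark}

Let $n$ be the number of iterates in $u_0$. Given $\eta$, let $m$ be the number of iterates in $u_0^\eta$, with a minus sign if time is reversed. The next proof compares normal forms along homoclinic loops, as in \cite{DKL,Os}.

\begin{proposition}\label{p.conj}
For each $\eta\in\cS_0$, there is an analytic map $\Theta_\eta$ into $S$, defined on a connected open set containing $q$ and $z_{u_2}$, with the following properties:
\begin{itemize}
\item $\Theta_\eta(q)=p_\eta$ and $D\Theta_\eta(q)$ is invertible;
\item $\Theta_\eta\circ\psi^n=\varphi^m\circ\Theta_\eta$ near $q$;
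\item $\Theta_\eta(z_{kl})=z_{kl}^\eta$ for all large $k,l$.
\end{itemize}
\end{proposition}

\begin{proof}
As $u_0$ is a square, the eigenvalues of $\psi^n$ at $q$ and of $\varphi^m$ at $p_\eta$ are positive. By Moser's theorem \cite{Mos}, there are analytic coordinates on a square around $q$ in which
$$\psi^n(\mathsf x,\mathsf y)=\big(\Delta(J)\,\mathsf x,\ \mathsf y/\Delta(J)\big),\qquad J=\mathsf{xy},$$
with $\Delta$ analytic and $\Delta(0)>1$. The same holds for $\varphi^m$ at $p_\eta$, and we mark the corresponding objects with tildes. Thanks to the padding, the orbits considered below lie in these charts at the beginning and at the end of each of the blocks $u_1$, $u_2$ and $u_0$.

On the orbit of $z_{u_1}$, the point at the end of $u_1$ lies on the $\mathsf y$-axis and is not the origin. The piece $\gamma$ of $W^u(q)$ through it is transverse to that axis. So $\gamma$ can be parametrized by $J$, with $\mathsf y=V(J)$, where $V$ is analytic and $V(0)\neq0$. Likewise, $z_{u_2}$ lies on the $\mathsf x$-axis, and its local stable curve is given by $\mathsf x=U(J)$ with $U(0)\ne0$.

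By \eqref{e.etalinear}, $\eta$ induces a linear map from the $\mathsf x$-axis to the $\widetilde{\mathsf x}$-axis. Transporting this map along $u_1$ and $u_1^\eta$ gives an analytic diffeomorphism $\gamma\to\widetilde\gamma$, which we write as $\widetilde J=\chi(J)$, with $\chi(0)=0$ and $\chi'(0)\ne0$. Consider any $z_u$ whose loop $u$ begins with $u_1u_0^k$, with $k$ large. Then this diffeomorphism sends the point of its orbit at the end of $u_1$ to the point of the orbit of $z^\eta_u$ at the end of $u_1^\eta$.

Apply this to $u=u_1u_0^ku_2$. Let $J_k\ne0$ be the value of $J$ at the end of $u_1$. After $k$ iterates of $\psi^n$, the point lies on the local stable curve of $z_{u_2}$. Therefore
$$U(J_k)V(J_k)=J_k\,\Delta(J_k)^k,\qquad \widetilde U(\chi(J_k))\,\widetilde V(\chi(J_k))=\chi(J_k)\,\widetilde\Delta(\chi(J_k))^k.$$
The first equation gives $J_k\to0$ and $k\asymp\log(1/|J_k|)$. Dividing the equations and taking logarithms of absolute values, we get
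$$A(J_k)=k\,B(J_k),\qquad B=\log\big((\widetilde\Delta\circ\chi)/\Delta\big),$$
where $A$ is analytic at $0$. If $B\not\equiv0$, the meromorphic germ $A/B$ grows logarithmically along $J_k$, which is impossible. So $\widetilde\Delta\circ\chi=\Delta$.

Put $D=(\widetilde V\circ\chi)/V$ and define, for small $|J|$,
$$\Theta_\eta(\mathsf x,\mathsf y)=\Big(\frac{\chi(J)}{J\,D(J)}\,\mathsf x,\ D(J)\,\mathsf y\Big).$$
This map is analytic and is invertible at the origin. It sends $J$ to $\chi(J)$, so it conjugates the two normal forms. On $\gamma$, it is the diffeomorphism constructed above. Applying $k$ iterates, we get $\Theta_\eta(z_{kl})=z_{kl}^\eta$. In the limit, $\Theta_\eta$ maps the segment $[q,z_{u_2}]$ of the $\mathsf x$-axis linearly onto the segment $[p_\eta,z_{u_2}^\eta]$, which lies in the second chart. We restrict $\Theta_\eta$ to a connected neighborhood of the first segment.
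\end{proof}

\subsection{End of the proof of Theorem \ref{t.A}}

Put $v_{kl}=m_g(z_{kl})$, so that $v_{kl}\to v$. We claim that, for all large $k,l$, there is $\eta\in\cS_0$ with
\begin{equation}\label{e.claim}
m_f(z_{kl}^\eta)=v_{kl}\qquad\text{and}\qquad m_f(z_{u_1}^\eta)<v.
\end{equation}

To see this, fix $k,l$ and consider the neutral loops $u^{(r)}=u(k,l)u_0^ru_1$. By \eqref{e.v}, $m_g(z_{u^{(r)}})\to v_{kl}$ as $r\to\infty$. Moreover, $m_g(z_{u^{(r)}})\ne v_{kl}$ for large $r$. Indeed, at each of the finitely many times when $v_{kl}$ is attained, the two orbits are distinct points of one local unstable manifold, on which $g$ is strictly monotone. At all other times, $g$ stays below $v_{kl}$ by a fixed margin.

Choose $s_r\in\cT$ strictly between $v_{kl}$ and $m_g(z_{u^{(r)}})$. Along a subsequence, Proposition \ref{p.marking} gives the same state $\eta$ for all the levels $s_r$. Applied to $u_1$, it shows that $v_1:=m_f(z_{u_1}^\eta)\le v_{kl}$. The set $\cS_0$ is finite and $v_{kl}$ is close to $v$, so \eqref{e.v} gives $v_1<\min\{v,v_{kl}\}$.

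By the same proposition, $s_r$ lies between $m_f(z_{kl}^\eta)$ and $m_f(z^\eta_{u^{(r)}})$. The latter number tends to $\max\{m_f(z_{kl}^\eta),v_1\}$, while $s_r\to v_{kl}>v_1$. Hence $m_f(z_{kl}^\eta)=v_{kl}$, and \eqref{e.claim} is proved.

Away from the block $u_2$, the orbits of $z_{kl}$ and $z^\eta_{kl}$ are close to the closures of the orbits of $z_{u_1}$ and $z_{u_1}^\eta$. By \eqref{e.v} and \eqref{e.claim}, both Markov values are therefore attained within a time $N$ that does not depend on $k,l$. By Proposition \ref{p.conj}, the analytic germ
$$\prod_{\eta\in\cS_0}\ \prod_{|i|,|j|\le N}\big(g\circ\psi^i-f\circ\varphi^j\circ\Theta_\eta\big)$$
at $z_{u_2}$ vanishes at $z_{kl}$ for all large $k,l$. By Remark \ref{r.dense}, one of its factors vanishes identically near $z_{u_2}$. By analytic continuation, this factor also vanishes near $q$. The germ
$$\Theta=\varphi^j\circ\Theta_\eta\circ\psi^{-i}$$
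at the periodic point $\psi^iq$ satisfies \eqref{e.main}. \qed

\subsection{Proof of Theorem \ref{t.B}}

(i) By (G1) and compactness, there is $N$ such that
$$\Phi=(f\circ\varphi^{mk})_{|k|\le N}$$
is an analytic embedding of $S$. Put $\Psi=(g\circ\psi^{nk})_{|k|\le N}$. By \eqref{e.main}, we have $\Psi=\Phi\circ\Theta$ near $q$. The compact submanifold $\Phi(S)$ is locally the zero set of analytic functions. So the interior of $\Psi^{-1}(\Phi(S))$ is closed, and therefore equals $S'$. The map $\Phi^{-1}\circ\Psi$ is the desired extension, and \eqref{e.main} holds everywhere by analytic continuation.

(ii) By (i), the germ $\Theta^{-1}$ extends too, so $\Theta$ is a diffeomorphism. Put $\theta=\Theta\circ\psi\circ\Theta^{-1}$. Since $\theta^n=\varphi^m$, the map $\theta$ commutes with $\varphi^m$. Hence it sends each saddle periodic point of $\varphi$ to one with a multiplicatively dependent multiplier. By (G2), $\theta$ preserves every saddle periodic orbit of $\varphi$. It then preserves the closure of every homoclinic orbit in $\Lambda$, since this closure is a Hausdorff limit of periodic orbits.

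Choose loops $u_0,u_1,u_2$ in $\Lambda$ such that $z_{u_1}$ and $z_{u_2}$ lie on distinct non-periodic orbits, and form the points $z_{kl}\to z=z_{u_2}$ as in Subsection \ref{ss.conj}. The point $\theta(z)$ is not periodic, so $\theta(z)=\varphi^jz$ for some $j$. For large $k,l$, the only point of the orbit closure of $z_{kl}$ near $\varphi^jz$ is $\varphi^jz_{kl}$. Thus $\theta(z_{kl})=\varphi^jz_{kl}$. By Remark \ref{r.dense} and analytic continuation, $\theta=\varphi^j$ on $S$.

Exchanging the two triples, we see that $\varphi$ is also a power of $\theta$. Since $\varphi$ has infinite order, $j=\pm1$. \qed

\end{document}
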